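# On the wave turbulence theory of Rossby waves: the kinetic equation to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-dimensional Euler equation on the $\beta$-plane, on a torus of size $L\gg1$, with Gaussian data of amplitude $\epsilon$. There is no viscosity, noise or truncation of the nonlinearity. We prove that the energy spectrum agrees with the Rossby wave kinetic equation to every order in $\tau=\epsilon^2t$, uniformly in the wave number. In large boxes this holds up to the kinetic time $\epsilon^{-2}$ divided by a power of $\log L$. The proof combines a counting algorithm for cubic Feynman graphs, the algebraic geometry of the resonance curves, and an enstrophy estimate in which the random coefficients are averaged in time.

## 1. Introduction

Rossby waves are the large-scale waves of the atmosphere and the oceans that are caused by the variation of the Coriolis force with latitude. Their statistical theory rests on a three-wave kinetic equation, obtained formally by Kenyon [Ke] and Longuet-Higgins–Gill [LG]. This equation is a basic tool in the study of zonal jets; see [Rh, CNQ]. We ask whether it follows from the equations of motion. To our knowledge, this had not been proved on any time scale.

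Kinetic theory is best understood for the cubic Schrödinger equation [LS, BGHS, CG], where Deng–Hani reached the kinetic time and beyond [DH1, DH2]. Semilinear three-wave models are treated below the kinetic time in [ACG, Br]. For Zakharov–Kuznetsov equations, Staffilani–Tran [ST] reach the kinetic time on a lattice with noise, and Ma [Ma] comes within a small power of it in dimension $d\ge3$ with viscosity. See also [BO] for the Benjamin–Ono equation.

Less is known for quasilinear equations. Deng–Ionescu–Pusateri [DIP] combined energy estimates with tree expansions to control random gravity waves almost up to the power $2/3$ of the kinetic time. Lü [Lü] obtained the first kinetic correction for quasilinear MMT equations on a comparable scale.

The $\beta$-plane equation is quasilinear and has no dissipation. Our proof has two parts.

(1) *Analysis of the Picard iterates.* We bound about $\log L$ iterates and identify their correlations at each fixed order.

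(2) *Stability.* We compare the solution with the sum of these iterates, in a norm in which transport loses no derivative.

### 1.1. The $\beta$-plane equation

On the torus $(\mathbb R/2\pi L\mathbb Z)^2$ we consider mean-zero solutions of
$$\partial_t\zeta+u\cdot\nabla\zeta+u_2=0,\qquad u=(-\partial_2\psi,\partial_1\psi),\qquad \Delta\psi=\zeta. \tag{1.1}$$
As for the 2D Euler equation, smooth data give global smooth solutions. Let $\mathbb Z_L^2=L^{-1}\mathbb Z^2$ and $\omega(k)=k_1/|k|^2$. All sums run over nonzero wave vectors. Write
$$\zeta(t,x)=\frac{\epsilon}{L}\sum_{k\in\mathbb Z_L^2}|k|\,a_k(t)\,e^{i(k\cdot x+\omega(k)t)},\qquad a_{-k}=\overline{a_k}.$$
The mean of $|u|^2$ is then $\epsilon^2L^{-2}\sum|a_k|^2$, and (1.1) becomes
$$\partial_ta=B_t(a,a),\qquad B_t(\phi,\phi')_k=\frac\epsilon L\sum_{p+q=k}b(p,q)\,e^{it\Omega(p,q)}\phi_p\phi'_q, \tag{1.2}$$
where
$$b(p,q)=\frac{(p\times q)(|p|^2-|q|^2)}{2|p||q||p+q|},\qquad \Omega(p,q)=\omega(p)+\omega(q)-\omega(p+q).$$

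### 1.2. The random data problem and main result

Fix an even nonnegative $f_0\in C_c^\infty(\mathbb R^2)$ with $f_0(0)=0$, and set
$$a_k(0)=\sqrt{f_0(k)}\,g_k. \tag{1.3}$$
The $g_k$ are standard complex Gaussians, independent except that $g_{-k}=\overline{g_k}$.

The Rossby wave kinetic equation is $\partial_\tau f=Q(f,f)$, where, with $q=k-p$,
$$Q(f,g)(k)=4\pi\int b(p,q)\big[b(p,q)f(p)g(q)+2b(k,-p)f(p)g(k)\big]\,\delta(\Omega(p,q))\,dp. \tag{1.4}$$
Here $\delta(\Omega)\,dp$ is arc length on the resonance curve divided by $|\nabla_p\Omega|$. The Taylor series $\sum\tau^mf_m$ of the solution with data $f_0$ is given by
$$f_{m+1}=\frac1{m+1}\sum_{j=0}^mQ(f_j,f_{m-j}). \tag{1.5}$$
By Lemma 3.1, each $f_m$ is bounded and compactly supported.

**Theorem 1.1.** *There is an absolute constant $A$ with the following property. Given $f_0$ as above, $\theta\in(0,1)$ and $M\ge1$, there are $c,C,L_0>0$ such that, if $L\ge L_0$, $\epsilon\in[L^{-1},1]$ and*
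$$1\le T\le\min\big(L^{1-\theta},\ \epsilon^{-2}(\log L)^{-2A}\big),\qquad \tau:=\epsilon^2T, \tag{1.6}$$
*then the solution of (1.2)–(1.3) satisfies*
$$\sup_{k}\Big|\mathbb E|a_k(T)|^2-\sum_{m=0}^M\tau^mf_m(k)\Big|\le C\tau^{M+1}+C\tau\,T^{-c}(\log L)^A. \tag{1.7}$$

### 1.3. Remarks

(1) *The time scale.* If $L=\epsilon^{-\alpha}$ with $\alpha>2$, the theorem reaches the kinetic time up to a power of $|\log\epsilon|$. An energy estimate based on $\|\nabla u\|_{L^\infty}$ stops at $\epsilon^{-1}$. We do not reach $T\approx\epsilon^{-2}$, and removing the logarithm remains open.

(2) *All orders.* In the same regime, take $\tau=(\log L)^{-2A}$. The last term in (1.7) is then smaller than every power of $\tau$. So the theorem verifies every Taylor coefficient of the nonlinear kinetic equation, and not only the first collision term.

(3) *Zonal modes.* If $k_1=0$, then $\Omega=p_1(|p|^{-2}-|q|^{-2})$, so $b(p,q)=0$ on the resonance curve and $f_m(k)=0$ for $m\ge1$. Thus exactly zonal modes gain no energy at any order, as the formal theory predicts [LG].

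### 1.4. Main ideas of the proof

- *A null structure.* In complex notation $\omega(z)=\operatorname{Re}(1/z)$. The phase $\Omega$ has critical points, but only at collinear triads, where $b$ vanishes. This gives a uniform bound for each loop of a Feynman graph.

- *Rigidity of the resonance curves.* Two different resonance curves meet in finitely many nondegenerate points. A short graph argument turns this into a power gain for every graph that does not contribute to the kinetic equation. The framework of couples and loop-by-loop counting comes from [LS, DH1].

- *Stability in enstrophy.* As in [DIP, Lü], the tree expansion is paired with an energy estimate. We do not estimate high Sobolev norms. The enstrophy of the remainder grows only through a smoothing quadratic form, whose integral over a time interval $I$ has norm about $\epsilon|I|^{1/2}$. Such cancellation in operator norm was used for random Schrödinger equations by Black–Drogin–Hernández [BDH]. We prove it by the trace method, as in [CG], and exploit it by a frequency splitting from the theory of rough transport equations [BG, DGHT].

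### 1.5. Organization

Section 2 reduces the theorem to four propositions. Section 3 studies the resonance curves, and Section 4 contains the counting algorithm. Section 5 identifies the kinetic terms. Section 6 controls the remainder.

## 2. Preliminaries and strategy of the proof

### 2.1. Some notation

Fix $T$ as in (1.6) and let $\ell=\log L$. Implicit constants may depend on $f_0,\theta,M$, and $L$ is large. The letter $\Lambda$ denotes a power of $\ell$ with an absolute exponent, which may change from line to line. Finitely many such powers occur. We choose $A\ge10$ so that all of them are at most $\ell^A$. Hence $\Lambda\tau\le\min(\ell^{-10},\tau^{1/2})$.

A *triad* consists of three nonzero vectors with sum zero. Let $m_-$ and $m_+$ be the smallest and largest lengths in the triad $(p,q,-p-q)$, and put
$$\gamma(p,q)=\frac{|p\times q|}{m_-m_+}\in[0,1],\qquad \mu(k)=\min(1,|k|),\qquad \rho_S(y)=\min(S,|y|^{-1}).$$
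The quantities $\gamma$, $|p\times q|$ and $\Omega$ are symmetric functions of the triad. The product of any two of the three lengths is at least $m_-m_+/2$, so
$$|b(p,q)|\le\frac{|p\times q|}{\min(|p|,|q|)}\le2\gamma(p,q)\,|p+q|. \tag{2.1}$$

Let $\langle\phi,\phi'\rangle_j=\sum|k|^j\phi_k\overline{\phi'_k}$. Conservation of energy and enstrophy says that, when $\phi_{-k}=\overline{\phi_k}$,
$$\langle B_t(\phi,\phi),\phi\rangle_j=0\qquad\text{for }j=0,2. \tag{2.2}$$
Unmarked norms are $\ell^2$ norms or the corresponding operator norms. For an interval $I$ we write $\langle I\rangle=\max(1,|I|)$.

### 2.2. The approximate solution and the main estimates

Let $N=\lceil\ell\rceil$ and define
$$a^{(0)}=a(0),\qquad a^{(n)}(t)=\sum_{n_1+n_2=n-1}\int_0^tB_s(a^{(n_1)},a^{(n_2)})\,ds,\qquad v=\sum_{n=0}^Na^{(n)}.$$
If $f_0$ is supported in $|k|\le K_0$, with $K_0\ge1$, then $a^{(n)}$ is supported in $|k|\le(n+1)K_0$. We set $K=(N+1)K_0\lesssim\ell$. Correlations of $a^{(n)}$ and $a^{(n')}$ vanish when $n+n'$ is odd.

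**Proposition 2.1 (Size of the iterates).** *For $n\le N$ and $t\le T$, we have $\mathbb E|a_k^{(n)}(t)|^2\lesssim(\Lambda\tau)^n$ uniformly in $k$.*

**Proposition 2.2 (Kinetic terms).** *For each fixed $m\ge1$ there is $c>0$ such that, uniformly in $k$,*
$$\sum_{n+n'=2m}\mathbb E\,a_k^{(n)}(T)\overline{a_k^{(n')}(T)}=\tau^mf_m(k)+O\big((\Lambda\tau)^mT^{-c}\big).$$

**Proposition 2.3 (Random operators).** *Let $\Phi(k,k')$ be deterministic and supported in $|k|,|k'|\le L^2$, with*
$$|\Phi(k,k')|\le\gamma(k-k',k')\sqrt{\mu(k)\mu(k')}. \tag{2.3}$$
*Let $X(t)$ be the matrix with entries $\frac\epsilon L\Phi(k,k')e^{it\Omega(k-k',k')}v_{k-k'}(t)$. With probability at least $1-L^{-100}$, every interval $I\subset[0,T]$ satisfies*
$$\Big\|\int_IX\,dt\Big\|\le\Lambda\epsilon\langle I\rangle^{1/2},\qquad\text{and}\qquad\int_I\|X\|\,dt\le\Lambda\epsilon\quad\text{if }|I|\le1. \tag{2.4}$$

**Proposition 2.4 (Stability).** *With probability at least $1-L^{-50}$, we have $\sup_{t\le T}\|a(t)-v(t)\|\le L^{-20}$.*

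*Proof of Theorem 1.1.* A polynomial $P$ of degree $d$ in Gaussian variables satisfies $\|P\|_{L^4}\lesssim3^{d/2}\|P\|_{L^2}$. So Proposition 2.1 gives $\mathbb E|v_k|^4\lesssim1$. Conservation of energy gives $\mathbb E|a_k|^4\le\mathbb E\|a(0)\|^4\lesssim L^4$. Using Cauchy–Schwarz on the exceptional event of Proposition 2.4, we get
$$\mathbb E|a_k(T)|^2=\mathbb E|v_k(T)|^2+O(L^{-20}).$$

Now expand $\mathbb E|v_k|^2$. We apply Proposition 2.2 to the terms with $n+n'=2m$ and $1\le m\le2M+1$. By Proposition 2.1, the higher terms sum to $O((\Lambda\tau)^{2M+2})=O(\tau^{M+1})$. The terms $\tau^mf_m$ with $M<m\le2M+1$ are also $O(\tau^{M+1})$. Since $\tau\ge L^{-2}$, this proves (1.7). ∎

## 3. Resonance curves and counting estimates

We use three standard facts about semialgebraic sets of bounded complexity.

- Such a set inside a disc of radius $d$ contains $L^2\cdot\text{area}+O(Ld+1)$ points of $\mathbb Z_L^2$ [Da].
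- Such a set either contains an arc or has a bounded number of points [BCR].
- A positive semialgebraic function of $\eta\in(0,1)$ is at least $\eta^{C}$ for small $\eta$, for some $C$ [BCR].

In this section $K\ge1$ is arbitrary.

**Lemma 3.1 (One resonance).** *Let $k\ne0$, $\lambda\in\mathbb R$ and $1\le S\le L$. Let $D$ be the intersection of $\{|p|\le K\}$ with a disc of radius $d\in[1/L,K]$. Then*
$$\int_D\mu(k)\gamma(p,k)\,\delta(\Omega(p,k)-\lambda)\,dp\lesssim K^3d, \tag{3.1}$$
$$L^{-2}\sum_{p\in D\cap\mathbb Z_L^2}\mu(k)\gamma(p,k)\,\rho_S(\Omega(p,k)-\lambda)\lesssim K^3d\,\ell. \tag{3.2}$$

*Proof.* In complex notation,
$$|\nabla_p\Omega(p,k)|=\Big|\frac1{p^2}-\frac1{(p+k)^2}\Big|=\frac{|k||2p+k|}{|p|^2|p+k|^2}\ge\frac{2|p\times k|}{|p|^2|p+k|^2}. \tag{3.3}$$
If $|k|\le3K$, then $|k|\gamma\lesssim K|p\times k|/(|p||p+k|)\lesssim K^3|\nabla_p\Omega|$. If $|k|\ge3K$, then $|\nabla_p\Omega|\ge\frac34K^{-2}$. In both cases $\mu\gamma\lesssim K^3|\nabla_p\Omega|$.

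The level sets of $\Omega(\cdot,k)$ lie on algebraic curves of degree at most four, so they have length $O(d)$ in $D$. This proves (3.1).

By the coarea formula, the integral of $\mu\gamma$ over $D\cap\{|\Omega-\lambda|\le h\}$ is $O(K^3dh)$. Apply the lattice point estimate to the superlevel sets of $\mu\gamma$ in this region. It shows that the corresponding normalized sum is $O(K^3dh+d/L)$. Summing over dyadic $h\in[1/S,1]$ gives (3.2), since the region $|\Omega-\lambda|\ge1$ contributes $O(d^2)$. ∎

**Lemma 3.2 (Rigidity).** *Let $w\ne w'$ be nonzero and let $\lambda,\lambda'\in\mathbb R$. There are at most $n_0$ points $z\notin\{0,-w,-w'\}$ with*
$$\Omega(z,w)=\lambda,\qquad\Omega(z,w')=\lambda',\qquad z\times w'\ne0,$$
*where $n_0$ is an absolute constant.*

*Proof.* It suffices to show that this set contains no arc. Suppose it does. Then a subarc lies on an irreducible complex algebraic curve. On the normalization of the projective closure of this curve, $z=z_1+iz_2$ and $\tilde z=z_1-iz_2$ are meromorphic functions. So are
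$$h_\alpha=\frac1{z+\alpha}+\frac1{\tilde z+\bar\alpha},\qquad\alpha\in\{0,w,w'\}.$$
On the arc, $h_\alpha=2\omega(z+\alpha)$. The three functions therefore differ by constants, and so have the same poles.

At a pole of $h_\alpha$ we have $z=-\alpha$ or $\tilde z=-\bar\alpha$. At a given point this can hold for at most two values of $\alpha$. Hence the $h_\alpha$ have no poles, and they are constant.

A level set of $\omega(\cdot+\alpha)$ lies on a circle with a vertical tangent at $-\alpha$, or on the vertical line through $-\alpha$. A circle has only two points with a vertical tangent. So the arc lies on a vertical line through $0$, $-w$ and $-w'$. This contradicts $z\times w'\neq0$. ∎

**Lemma 3.3 (Two resonances).** *For each $K$ there is $c_0\in(0,1/2]$ such that the following holds with $\eta=T^{-c_0}$. If $|w|,|w'|\le K$ and $|w|,|w'|,|w-w'|\ge\eta$, then*
$$L^{-2}\sum_{|z|\le K}\mu(w)\gamma(z,w)\rho_T(\Omega(z,w)-\lambda)\cdot\mu(w')\gamma(z,w')\rho_T(\Omega(z,w')-\lambda')\lesssim_K\eta\,T\ell.$$

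*Proof.* By (3.2) we may assume that $T$ is large. The same estimate handles the following parts of the sum:

- the part where one of $|\Omega(z,w)-\lambda|$ and $|\Omega(z,w')-\lambda'|$ exceeds $T^{-1/2}$;
- the part where $\gamma(z,w')\le\eta$;
- the part where $z$ lies in any given disc of radius $\eta$, in particular the discs centered at $0,-w,-w'$.

It remains to cover the other points $z$ by $n_0$ discs of radius $\eta$.

Consider all configurations $(w,w',z_0,\dots,z_{n_0})$ in the disc of radius $K$ for which the quantities
$$|w|,\quad|w'|,\quad|w-w'|,\quad|z_i|,\quad|z_i+w|,\quad|z_i+w'|,\quad\gamma(z_i,w'),\quad|z_i-z_j|\ \ (i\ne j)$$
are at least $\eta$. They form a compact set. Let $\varphi(\eta)$ be the minimum on this set of
$$\max_i\big(|\Omega(z_i,w)-\Omega(z_0,w)|+|\Omega(z_i,w')-\Omega(z_0,w')|\big).$$
The function $\varphi$ is semialgebraic, and it is positive by Lemma 3.2. So $\varphi(\eta)\ge\eta^{C_0}$ for small $\eta$. If $c_0<1/(2C_0)$, then $\varphi(\eta)>4T^{-1/2}$. Hence the remaining set does not contain $n_0+1$ points that are $\eta$-separated, which gives the required cover. ∎

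## 4. Graphs and counting algorithm

### 4.1. Trees, couples and graphs

The iterate $a_k^{(n)}(t)$ is a sum over planar binary trees with $n$ branching vertices. A vertex $x$ has two ordered *inputs*, with momenta $p$ and $q$, and one *output*, with momentum $p+q$. It carries the factor $\frac\epsilon Lb(p,q)e^{it_x\Omega(p,q)}$. Its time $t_x\in[0,t]$ is smaller than that of its parent. The leaves carry the initial data.

By Wick's formula, $\mathbb E\,a_k^{(n)}a_{-k}^{(n')}$ is a sum over *couples*, that is, pairs of trees whose leaves are matched. Join the two roots to an extra vertex $*$, and merge each matched pair of leaves into one edge, which carries a factor $f_0$. This gives a connected multigraph $G$ with $V=n+n'$ cubic vertices and one vertex $*$ of degree two. For $0<V\lesssim\ell^2$ there are at most $\Lambda^V$ couples.

The momenta $(k_e)$ form a *flow*: they sum to zero at each vertex. A bridge would have zero momentum, so only bridgeless graphs contribute. For these graphs, $G\setminus\{*\}$ is connected and flows have $V/2+1$ free vector parameters.

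Let $\gamma_x$ and $\Omega_x$ be the values of $\gamma$ and $\Omega$ on the triad at $x$. Each edge is an output or carries $f_0\lesssim\mu$. By (2.1), the product of all the factors $|b|$ and $f_0$ is therefore
$$\lesssim\Lambda^V\prod_x\gamma_x\prod_e\mu(k_e).$$

### 4.2. Time integration

Expand $\mathbf 1_{s>0}$ on $(-T,T)$ in a Fourier series, and truncate it at $J=\exp(\ell^4)$ terms. The partial sum is uniformly bounded. Its error in $L^1$ is $O(TJ^{-1/2})$, and the absolute values of its coefficients sum to $O(\ell^4)$.

Replace each ordering constraint between a child and its parent by this partial sum. The time integral changes by at most $(CT)^VJ^{-1/2}$. There are at most $L^{CV}$ flows, so this error is negligible for $V\lesssim\ell^2$.

The times now decouple. The integral in $t_x$ is at most $2\rho_T(\Omega_x-\lambda_x)$, where the shift $\lambda_x$ does not depend on the flow. So the contribution of a couple is
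$$\lesssim(\Lambda\epsilon)^V\big(S_G(k)+L^{-2}\big),\qquad S_G(k):=\sup_{(\lambda_x)}L^{-V}\sum_{\text{flows}}\prod_e\mu(k_e)\prod_x\gamma_x\,\rho_T(\Omega_x-\lambda_x). \tag{4.1}$$
The sum is over flows with $0<|k_e|\le K$ and with momentum $k$ through $*$.

### 4.3. The algorithm

Fix the momentum $k$ on an edge $e_0$, and visit the cubic vertices one at a time. The first vertex is an endpoint of $e_0$, which is its *entry edge*. Every later vertex must be joined to an earlier one by an edge other than $e_0$, and we choose one such edge as its entry edge.

Call an edge *determined* if its momentum is a linear function of $k$ and the variables chosen so far. When we visit $x$, its entry edge is determined. If its other two edges are not, we call $x$ *active* and take the momentum on one of them as a new variable $p_x$. In either case, all edges at $x$ are then determined.

At the end, $k$ and the $p_x$ are coordinates on the space of flows. So exactly $V/2$ vertices are active. The edges carrying these coordinates form the complement of a spanning tree. Hence every $k_e$ is an integer combination of the coordinates.

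We sum over the $p_x$ in reverse order. At an inactive vertex we use $\rho_T\le T$. At an active vertex $x$ with entry edge $e$, the factor $\mu(k_e)\gamma_x\rho_T(\Omega_x-\lambda_x)$ depends only on $p_x$ and earlier variables. By (3.2), its normalized sum is at most $\Lambda$. No entry edge is used twice.

*Inserting a bubble* in an edge means placing two new vertices on it and doubling the segment between them. We call $G$ *regular* if it is obtained from a single loop at $*$ by such insertions.

**Lemma 4.1.** *Let $G$ be a bridgeless graph as above.*

*(i) We have $S_G(k)\le(\Lambda T)^{V/2}$.*

*Suppose now that $V$ and $K$ are bounded independently of $L$, and let $\eta\in[1/L,1]$.*

*(ii) Let $Y$ be an integer combination of edge momenta that does not vanish identically on flows. The part of $S_G(k)$ where $|Y|\le\eta$ is $\lesssim\eta(\Lambda T)^{V/2}$.*

*(iii) If $G$ is regular, the part where the triad at a given vertex has $|p\times q|\le2\eta^3$ is $\lesssim\eta(\Lambda T)^{V/2}$.*

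*(iv) If $G$ is not regular, then $S_G(k)\lesssim T^{-c_0}(\Lambda T)^{V/2}$.*

*Proof.* (i) Run the algorithm with $e_0$ one of the two edges at $*$. The other edge at $*$ is never an entry edge, so its weight $\mu(k)$ is left unused.

(ii) Write $Y$ in the coordinates. If it involves some $p_x$, then the last such variable is confined to a disc of radius $\eta$, and (3.2) gains a factor $\eta$. Otherwise $Y$ is a nonzero integer multiple of $k$, and the unused weight gives $\mu(k)\le\eta$.

(iii) The two vertices of a bubble carry the same triad up to sign. So every vertex of a regular graph has such a twin. The twin visited second is inactive, and its factor $\gamma$ is unused. If $|p\times q|\le2\eta^3$, then either $\gamma\le2\eta$, or a vector of the triad has length at most $\eta$. In the second case we apply (ii).

(iv) Suppose that two cubic vertices are joined by a double edge. Sum first over the momentum in this bubble, using (3.2) and the weight of one of its two outer edges. This gives $S_G\le\Lambda T\,S_{G'}$, where $G'$ is $G$ with the bubble removed. The graph $G'$ is again bridgeless and not regular. So we may assume that $V>0$ and that there are no such double edges.

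Stop the algorithm just before the last active vertex. The flows for which $k$ and all earlier variables vanish have one free parameter. Hence the undetermined edges form a single cycle $Z$. This cycle avoids $*$, so it has length $n\ge3$. Orient it, and let $e_1,\dots,e_n$ be its edges, with momenta $k_{(1)},\dots,k_{(n)}$ and indices taken modulo $n$.

We claim that $k_{(i)}-k_{(i+2)}$ does not vanish identically on flows for some $i$. Suppose not. The third edge at the vertex between $e_2$ and $e_3$ is not a bridge. It therefore starts a path that first returns to $Z$ at a different vertex. Close this path with the arc of $Z$ that ends in $e_2$. The resulting cycle carries a flow that is nonzero on $e_2$ and zero on $e_3$. By assumption, this flow is zero on $e_1$ and nonzero on $e_4$. The first fact forces the arc to be $\{e_2\}$, and the second then gives $e_4=e_2$. This is impossible, and the claim follows.

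For such an $i$, take $z=k_{(i+1)}$ as the last variable, and write $k_{(i)}=z+w$ and $k_{(i+2)}=z+w'$. Then $\pm w$ and $\pm w'$ are the momenta on the third edges at the endpoints $x,y$ of $e_{i+1}$. These two edges are determined and distinct, and their weights have not been used. None of $w$, $w'$, $w-w'$ vanishes identically.

Let $\eta=T^{-c_0}$. If one of these three vectors has length at most $\eta$, we apply (ii). Otherwise we sum the factors at $x$ and $y$ over $z$ by Lemma 3.3, which gives $\eta T\ell$. The $V/2-1$ earlier active vertices each give $\Lambda$, and the remaining $V/2-1$ vertices each give $T$. ∎

Proposition 2.1 follows from (4.1) and Lemma 4.1(i).

### 4.4. Proof of Proposition 2.3

Let $|I|\ge1$ and $X_I=\int_IX\,dt$. Expand $\mathbb E\operatorname{tr}(X_I^*X_I)^N$. Each term is a cubic graph made of a cycle $x_1,\dots,x_{2N}$, with a tree of order $n_i\le N$ attached at $x_i$ and all leaves matched. It has $V=2N+n\lesssim\ell^2$ vertices, where $n=\sum n_i$.

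By (2.3), each cycle edge receives a weight $\mu^{1/2}$ from each of its endpoints. The times at the $x_i$ range over $I$. So Subsection 4.2 applies, with $\rho_{|I|}$ in place of $\rho_T$ at these vertices.

Let $e_0$ be the edge from $x_{2N}$ to $x_1$. Its momentum takes $O(L^6)$ values. Call the components left after deleting the cycle edges *clusters*. As there are no bridges, each cluster contains at least two of the $x_i$. So there are at most $N$ clusters.

Visit $x_1,x_2,\dots$ in order, entering through the cycle edges. Immediately after the first $x_i$ of a cluster, visit all the tree vertices of that cluster. Then only the first $x_i$ of each cluster can be active. At such a vertex we take the momentum of the attached tree, which has length at most $K$, as the new variable. Note that (3.2) places no restriction on the entry momentum.

Thus at least $N$ of the $V/2$ inactive vertices lie on the cycle. Since $|I|\le T$, the graph contributes at most $L^6(\Lambda\epsilon)^V|I|^NT^{n/2}$. Summing over graphs,
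$$\mathbb E\|X_I\|^{2N}\lesssim L^6(\Lambda\epsilon^2|I|)^N\Big(\sum_{j\le N}(\Lambda\tau)^{j/2}\Big)^{2N}\lesssim L^6(\Lambda\epsilon^2|I|)^N.$$

For $X(t)$ at a fixed time, the factors $\rho_{|I|}$ are replaced by $1$, and an active $x_i$ costs $O(K^2)$. The same argument gives $\mathbb E\|X(t)\|^{2N}\lesssim L^6(\Lambda\epsilon^2)^N$. By Jensen's inequality, this also bounds the moment of $\int_I\|X\|\,dt$ when $|I|\le1$.

Now apply Markov's inequality, with an extra factor $\ell$ in $\Lambda$. Each bound in (2.4) fails for a given interval with probability $O(L^6\ell^{-2N})$. Take a union bound over the $O(L)$ dyadic intervals of length at least one, intersected with $[0,T]$. Any interval is a union of at most two dyadic intervals of each length and two pieces of unit intervals, so (2.4) follows. ∎

## 5. Regular couples and proof of Proposition 2.2

Here $m$ is fixed and constants may depend on it. All momenta are bounded.

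### 5.1. Removing degenerate triads

Let $\chi:\mathbb R\to[0,1]$ be smooth and even, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Put
$$\eta=T^{-c_1},\qquad b^\eta(p,q)=b(p,q)\,\chi\big((p\times q)/\eta^3\big),$$
where $c_1\in(0,\theta/12]$ will be chosen later. Define $Q^\eta$ and $f_j^\eta$ by (1.4)–(1.5), with $b^\eta$ in place of $b$.

By (4.1) and Lemma 4.1(iii)–(iv), we may discard the couples that are not regular and replace $b$ by $b^\eta$ in the others. The error is $O((\Lambda\tau)^m(T^{-c_0}+\eta))$.

### 5.2. Closed equations for regular couples

Cutting a regular graph open at $*$ gives a *regular line*. By induction on the insertions, a regular line is, in a unique way, a chain of blocks. Each block consists of two vertices joined by two regular lines. The empty chain is a single edge.

In a couple, following outputs from any vertex leads to $*$. So no line can have both ends attached to outputs. Counting $*$ as an input, there are two kinds of lines. A *correlation line* joins two inputs, and a *response line* joins an input to an output.

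For the same reason, the two outer half-edges of a block cannot both be inputs. This leaves two kinds of blocks.

- If one outer half-edge is an output, the block contains one response line and one correlation line. The inputs can be ordered in four ways.
- If both are outputs, the block contains two correlation lines. The inputs can be matched in two ways.

A response line is a chain of blocks of the first kind, all oriented in the same direction. A correlation line consists of two such chains, joined either by an edge carrying $f_0$ or by a block of the second kind. Conversely, every correlation line built in this way is a regular couple.

Let $\mathcal C_k(t,s)$ be the sum of the regular couples in $\mathbb E\,a_k(t)a_{-k}(s)$. Let $\mathcal R_k(t,s)$, for $t\ge s$, be the sum of the response lines. Both are formal series in $\epsilon^2$. With $q=k-p$, the two kinds of blocks give
$$\Sigma_k(t,s)=\frac{4\epsilon^2}{L^2}\sum_pb^\eta(p,q)\,b^\eta(k,-p)\,e^{i(t-s)\Omega(p,q)}\,\mathcal C_p(t,s)\,\mathcal R_q(t,s),$$
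$$F_k(t,s)=\frac{2\epsilon^2}{L^2}\sum_pb^\eta(p,q)^2\,e^{i(t-s)\Omega(p,q)}\,\mathcal C_p(t,s)\,\mathcal C_q(t,s).$$
The description of the lines gives
$$\partial_t\mathcal R_k(t,s)=\int_s^t\Sigma_k(t,s')\mathcal R_k(s',s)\,ds',\qquad\mathcal R_k(s,s)=1, \tag{5.1}$$
$$\mathcal C_k(t,s)=\mathcal R_k(t,0)f_0(k)\overline{\mathcal R_k(s,0)}+\int_0^t\!\!\int_0^s\mathcal R_k(t,t')F_k(t',s')\overline{\mathcal R_k(s,s')}\,ds'dt'.$$
These are the direct interaction equations of Kraichnan [Kr, Wy]. They imply that $\mathcal C_k(s,t)=\overline{\mathcal C_k(t,s)}$ and
$$\partial_t\mathcal C_k(t,s)=\int_0^t\Sigma_k(t,s')\mathcal C_k(s',s)\,ds'+\int_0^sF_k(t,s')\overline{\mathcal R_k(s,s')}\,ds'. \tag{5.2}$$

The recursion makes sense for all $k\in\mathbb R^2$, with $p$ still on the lattice. A superscript $j$ will denote the coefficient of $\epsilon^{2j}$. Each $\mathcal C^j$ has bounded support in $k$.

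### 5.3. Decay of the memory kernels

Write $O_*(Y)$ for a smooth function whose derivatives in the momenta are bounded, locally uniformly, by a constant times $\eta^{-C}Y$. The exponent $C$ may depend on $m$ and the order of the derivative, but not on $c_1$.

Suppose that $\Theta(k,p)=O_*(Y)$ is supported where $|p|\lesssim1$ and $|p\times k|\ge\eta^3$. Then, for $|\sigma|\le T$,
$$\int\Theta e^{i\sigma\Omega(p,q)}dp=O_*(Y\langle\sigma\rangle^{-3}),\qquad L^{-2}\sum_p\Theta e^{i\sigma\Omega(p,q)}=\int\Theta e^{i\sigma\Omega(p,q)}dp+O_*(YL^{-3}). \tag{5.3}$$

Indeed, on the support all three lengths are $\gtrsim\eta^3$. So $\Omega=O_*(1)$ there, and $\eta^3\lesssim|\nabla_p\Omega|\lesssim\eta^{-6}$ by (3.3). The first estimate follows by repeated integration by parts in $p$.

For the second estimate we use Poisson summation. Since $T\eta^{-6}\le L^{1-\theta/2}$, the phase $\sigma\Omega+2\pi L\nu\cdot p$ has gradient at least $L|\nu|$ for every nonzero $\nu\in\mathbb Z^2$. We then integrate by parts again. In both estimates, derivatives in $k$ produce powers of $\sigma$, which are absorbed by further integrations by parts.

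We now have, for $j\le m$ and times in $[0,T]$,
$$\mathcal C^j,\mathcal R^j=O_*(T^j),\qquad\partial_t\mathcal C^j,\partial_t\mathcal R^j=O_*(T^{j-1}),\qquad\Sigma^j,F^j=O_*(T^{j-1}\langle t-s\rangle^{-3}). \tag{5.4}$$
This follows by induction from $\mathcal C^0=f_0$ and $\mathcal R^0=1$. The third bound follows from (5.3) and the first bound at lower orders. The second then follows from (5.1)–(5.2), and it holds for $\partial_s\mathcal C^j$ by symmetry. The first follows by integration in time.

### 5.4. The kinetic limit

Let $n^j(t)=\mathcal C^j(t,t)$, which is real. By (5.2), $\frac d{dt}n^j$ is the coefficient of $\epsilon^{2j}$ in
$$2\operatorname{Re}\int_0^t\Big[\Sigma_k(t,t-\sigma)\,\mathcal C_k(t-\sigma,t)+F_k(t,t-\sigma)\,\overline{\mathcal R_k(t,t-\sigma)}\Big]d\sigma.$$
Insert the definitions of $\Sigma$ and $F$. Each term contains three factors $\mathcal C$ or $\mathcal R$, of total order $j-1$. We make three replacements.

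- We evaluate these factors at equal times $(t,t)$. By (5.4), their product changes by $O_*(\sigma T^{j-2})$. By (5.3), the error is $O(\eta^{-C}T^{j-2})$.
- We replace the sum over $p$ by an integral. The error is $O(\eta^{-C}T^jL^{-3})$.
- We extend the $\sigma$ integral to $(0,\infty)$. The error is $O(\eta^{-C}T^{j-1}\langle t\rangle^{-2})$.

For real $\Theta$ we have $\operatorname{Re}\int_0^\infty\!\int\Theta e^{i\sigma\Omega}dp\,d\sigma=\pi\int\Theta\,\delta(\Omega)\,dp$. Therefore
$$\frac d{dt}n^j=\sum_{i+i'=j-1}Q^\eta(n^i,n^{i'})+O\big(\eta^{-C}(T^{j-2}+T^{j-1}\langle t\rangle^{-2})\big).$$

For functions supported in a fixed ball, (2.1) and (3.1) give
$$|Q(f,g)(k)|+|Q^\eta(f,g)(k)|\lesssim\|f\|_\infty\big(|k|\,\|g\|_\infty+|g(k)|\big). \tag{5.5}$$
Integrating in time and using induction on $j$, we obtain
$$n^j(t)=t^jf_j^\eta+O(\eta^{-C}T^{j-1}). \tag{5.6}$$

It remains to remove $\eta$. By (5.5), we have $|f_j(k)|\lesssim|k|$. On the support of the kernel of $Q-Q^\eta$, either $\gamma\le2\eta$ or one of $|p|,|q|,|k|$ is at most $\eta$. Each case gains a factor $\eta$:

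- if $\gamma\le2\eta$, because the kernel contains $\gamma^2$ and (3.1) uses only one power;
- if $|p|\le\eta$ or $|q|\le\eta$, by (3.1) with $d=\eta$;
- if $|k|\le\eta$, by (5.5).

Hence $(Q-Q^\eta)(f_i,f_{i'})=O(\eta)$, and induction gives $\|f_j^\eta-f_j\|_\infty\lesssim\eta$.

Finally, choose $c_1$ so small that $\eta^{-C}\le T^{1/2}$ in (5.6). Taking $j=m$ and $t=T$, and multiplying by $\epsilon^{2m}$, proves Proposition 2.2. ∎

## 6. Treatment of the remainder

We prove Proposition 2.4. The remainder $r=a-v$ satisfies $r(0)=0$ and
$$\partial_tr=\mathcal M(t)r+B_t(r,r)+\mathcal E,\qquad\mathcal M(t)r=2B_t(v,r),\qquad\mathcal E=\sum_{\substack{n,n'\le N\\ n+n'\ge N}}B_t(a^{(n)},a^{(n')}). \tag{6.1}$$
We use the Hilbert spaces $H_\pm$ with norms
$$\|r\|_+^2=\sum(|k|^{-1}+|k|^2)|r_k|^2,\qquad\|r\|_-^2=\sum(|k|^{-1}+1)|r_k|^2.$$
The weight $|k|^{-1}$ supplies the factors $\mu$ in (2.3). Let $P_R$ be the projection onto $|k|\le R$.

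### 6.1. The energy identity

Polarizing (2.2) gives $2\langle B_t(v,r),r\rangle_2=-\langle B_t(r,r),v\rangle_2$. Together with (2.2) itself, this yields
$$\frac12\frac d{dt}\|r\|_+^2=\mathcal S_t(r,r)+\langle B_t(r,r),r\rangle_{-1}+\langle\mathcal E,r\rangle_+, \tag{6.2}$$
where
$$\mathcal S_t(r,r)=\frac\epsilon L\sum_{k,k'}\Big[\frac{2b(k-k',k')}{|k|}-|k-k'|^2b(k',-k)\Big]e^{it\Omega(k-k',k')}\,v_{k-k'}\,r_{k'}\,\overline{r_k}.$$
By (2.1), the bracket is $O(K^3\gamma)$ on the support of $v$. So the form $\mathcal S_t$ is bounded on $H_-$, which is one derivative weaker than $H_+$.

Let $\mathcal S^{\rm lo}$ be the part of $\mathcal S$ with $|k|,|k'|\le L^2$, and let $\mathcal S^{\rm hi}$ be the rest.

### 6.2. The good event

Consider the form $\mathcal S^{\rm lo}$ on $H_-$ and the operators
$$P_L\mathcal M:H_+\to H_-,\qquad\langle k\rangle^{-1}P_L\mathcal M:H_-\to H_-.$$
In orthonormal bases, each is $\Lambda$ times a matrix of the type in Proposition 2.3. To see this, use (2.1), the bound $\langle k\rangle\lesssim K\langle k'\rangle$, and
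$$|k|(1+|k|^{-1})^{1/2}\lesssim\mu(k)^{1/2}\langle k\rangle,\qquad(1+|k'|^{-1})^{-1/2}\le\mu(k')^{1/2},\qquad(|k'|^{-1}+|k'|^2)^{-1/2}\lesssim\frac{\mu(k')^{1/2}}{\langle k'\rangle}.$$

Fix $\kappa=\Lambda\epsilon\ge L^{-1}$, with $\Lambda$ large enough, and note that $\kappa^2T\le\ell^{-10}$. We say that a family $Y(t)$ of operators *has size $\alpha$* if
$$\Big\|\int_IY\Big\|\le\alpha\kappa\langle I\rangle^{1/2}\ \text{ for all }I,\qquad\int_I\|Y\|\le\alpha\kappa\ \text{ for }|I|\le1.$$
By Proposition 2.3, the three families above have size $1$ outside an event of probability $3L^{-100}$.

Proposition 2.1 and Cauchy–Schwarz give $\mathbb E\int_0^T\|\mathcal E\|_+\,dt\le L^C\ell^{-N}\le L^{-200}$. So, with total probability at least $1-L^{-50}$, we also have
$$\int_0^T\|\mathcal E\|_+\,dt\le L^{-100},\qquad\|a(0)\|\le L^2. \tag{6.3}$$
The rest of the argument is deterministic and takes place on this event.

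Since $\partial_tv=B_t(v,v)-\mathcal E$, (2.2) gives $\|v(t)\|\le2L^2$. Hence $\|v\|_{\ell^1}\lesssim KL^3$, and
$$|\mathcal S_t^{\rm hi}(r,r)|\lesssim K^4L^{-2}\|r\|_+^2. \tag{6.4}$$
Also, (2.1) and the inequalities of Young and Hölder give
$$|\langle B_t(r,r),r\rangle_{-1}|\lesssim L^{-1}\|r\|_{\ell^{3/2}}^3\lesssim\|r\|_+^3,\qquad\|P_LB_t(r,r)\|_-\lesssim L^2\|r\|^2. \tag{6.5}$$

### 6.3. A time averaging lemma

The next lemma is the endpoint case of Young's integration estimate.

**Lemma 6.1.** *Suppose that $Y(t)$ has size $\alpha$, and that $\|y(t)-y(s)\|\le\alpha'\kappa\langle[s,t]\rangle^{1/2}$ for all $s\le t$. Then, for $I\subset[0,T]$ with left endpoint $s$,*
$$\Big\|\int_IY(t)\big(y(t)-y(s)\big)\,dt\Big\|\lesssim\alpha\alpha'\ell\,\kappa^2\langle I\rangle.$$

*Proof.* Bisect $I$ repeatedly until the pieces have length at most one. At generation $j$, freeze $y$ at the left endpoint of each piece. Passing to the next generation changes the integral by $2^j$ terms, each of norm $O(\alpha\alpha'\kappa^22^{-j}|I|)$. There are $O(\ell)$ generations. Unfreezing $y$ on the $O(\langle I\rangle)$ final pieces costs $O(\alpha\alpha'\kappa^2)$ for each piece. ∎

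### 6.4. The bootstrap

Let $\vartheta=L^{-20}$, and assume that $\|r\|_+\le\vartheta$ on $[0,T']\subset[0,T]$. We show that in fact $\|r\|_+\le\vartheta/2$ there.

**Step 1: time regularity.** Let $H<\infty$ be the best constant such that
$$\|r(t)-r(s)\|_-\le H\vartheta\,\kappa\langle[s,t]\rangle^{1/2}\qquad\text{for }0\le s\le t\le T'.$$
Fix $I=[s,t]$ and put
$$\varpi=\kappa\langle I\rangle^{1/2}\in[L^{-1},\ell^{-5}],\qquad R=(\ell^2\varpi)^{-1}\in[1,L].$$
The high frequencies satisfy
$$\|(1-P_R)(r(t)-r(s))\|_-\lesssim\vartheta/R=\ell^2\varpi\vartheta.$$

For the low frequencies, (6.1) gives
$$P_R(r(t)-r(s))=\Big(\int_IP_R\mathcal M\Big)r(s)+\int_IP_R\mathcal M(t')\big(r(t')-r(s)\big)\,dt'+\int_IP_R\big(B_{t'}(r,r)+\mathcal E\big)\,dt'.$$
We estimate the three terms in $H_-$. The first is at most $\varpi\vartheta$. Since $P_R\mathcal M$ has size $O(R)$ on $H_-$, Lemma 6.1 bounds the second by
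$$O(R\,H\vartheta\,\ell\,\varpi^2)=O(H\vartheta\varpi/\ell).$$
By (6.3) and (6.5), the third is $O(L^3\vartheta^2+L^{-100})$, which is less than $\varpi\vartheta$.

Thus $H\lesssim\ell^2+H/\ell$, and so $H\lesssim\ell^2$.

**Step 2: the energy increment.** View $\mathcal S_t^{\rm lo}$ as a linear functional on the trace class operators on $H_-$. It has size $1$. Let $y(t)=r(t)\otimes\overline{r(t)}$. Then $y(0)=0$, and by Step 1 the hypothesis of Lemma 6.1 holds in trace norm with $\alpha'\lesssim\ell^2\vartheta^2$. Hence, for $t\le T'$,
$$\Big|\int_0^t\mathcal S_s^{\rm lo}(r,r)\,ds\Big|\lesssim\ell^3\kappa^2T\vartheta^2\le\ell^{-7}\vartheta^2.$$
Integrating (6.2) and using (6.3)–(6.5), we obtain
$$\|r(t)\|_+^2\lesssim\big(\ell^{-7}+K^4L^{-2}T+\vartheta T\big)\vartheta^2+L^{-100}\vartheta.$$
For large $L$ this is at most $\vartheta^2/4$. By continuity, $\|r\|\le\|r\|_+\le\vartheta$ on all of $[0,T]$. This proves Proposition 2.4 and completes the proof of Theorem 1.1. ∎
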